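\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,booktabs}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}

\title[Exponents of generalized Moore spectra]{Exponential growth of the exponents of generalized Moore spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

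\begin{document}

\begin{abstract}
We prove that at every prime the exponents of a generalized Moore spectrum $S/(p^{i_0},v_1^{i_1},\dots,v_n^{i_n})$ grow at least exponentially with the height. At the prime $2$ we show that $i_1<i_2<\dots<i_n$ and $i_k\geq 2^{k+1}$. At an odd prime we show that the $p$-adic valuation of $i_k$ is at least $\lfloor k/p\rfloor-6$. The proof combines equivariant differentials at low heights with a general obstruction to realizing $p$-torsion $BP_*BP$-comodules.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Motivation and main results}

The periodicity theorem of Hopkins and Smith \cite{HS98} provides every finite $p$-local spectrum of type $n$ with a $v_n$-self map. Starting from the sphere and taking cofibers repeatedly, one obtains the generalized Moore spectra
\[
S/(p^{i_0},v_1^{i_1},\dots,v_n^{i_n}).
\]
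Periodic families in the stable homotopy groups of spheres are built from these complexes, and the exponents govern their periods. The periodicity theorem does not say how large the exponents have to be. This is a long-standing problem; see the introductions of \cite{BE20,CH25}.

Exact answers are known in a few cases at low heights. At the prime $2$, the minimal self map of $S/2$ is $v_1^4$ \cite{Ada66}, and that of $S/(2,v_1^4)$ is $v_2^{32}$ \cite{BHHM08}. At the prime $3$, the minimal self map of $S/(3,v_1)$ is $v_2^9$ \cite{BP04}. When all exponents are $1$, one has the Smith--Toda complex $V(n)$. Nave \cite{Nav10} showed that $V((p+1)/2)$ does not exist for $p\geq 7$. In the other direction, every $V(n)$ has recently been constructed at some prime \cite{OAI26}, and $V(4)$ at all $p\geq 11$ \cite{Ang26}.

For arbitrary exponents and arbitrary heights, the only topological restriction that we know of is due to Carrick and Hill \cite{CH25}. Write $\nu_p$ for the $p$-adic valuation. They prove that at the prime $2$
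\begin{equation}\label{eq:CH}
\nu_2(i_0i_1\cdots i_n)>\nu_2(n),
\end{equation}
and they ask whether this can be sharpened at height $4$. These results leave open whether the exponents must grow at all. For instance, none of them excludes $S/(2,v_1^4,v_2^{32},v_3^{32},\dots,v_n^{32})$ for any $n$.

In this paper we show that the exponents must grow, and that they do so exponentially.

\begin{thmx}\label{thm:A}
Let $p=2$ and $n\geq 1$. If $S/(2^{i_0},v_1^{i_1},\dots,v_n^{i_n})$ exists, then $i_1<i_2<\dots<i_n$, and for $1\leq k\leq n$ we have
\[
i_k\geq 2^{k+1}\qquad\text{and}\qquad 2^k\mid i_k .
\]
Furthermore, $\nu_2(i_0i_1\cdots i_n)\geq \frac{n(n+1)}{2}+1$.
\end{thmx}

\begin{thmx}\label{thm:B}
Let $p$ be odd. If $S/(p^{i_0},v_1^{i_1},\dots,v_n^{i_n})$ exists, then there is no $k\geq 7p$ with $i_k=i_{k+1}=\dots=i_{k+p-1}$. For $1\leq k\leq n$ we have
\[
\nu_p(i_k)\geq \lfloor k/p\rfloor-6 .
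\]
\end{thmx}

Theorem~\ref{thm:A} replaces the logarithmic bound \eqref{eq:CH} by a quadratic one. At height $4$ it raises the lower bound for the valuation from $3$ to $11$. It also says that the self map $v_n^{i_n}$ has degree at least $2^{n+2}(2^n-1)$, which is the period of the Real Johnson--Wilson theory $ER(n)$. By \cite{OAI26}, the bound in Theorem~\ref{thm:B} has to depend on $p$.

Our use of norms at low heights follows the computation of $\pi_*\E_2^{hQ_8}$ by Duan, Kong, Li, Lu and Wang \cite{DKLLW}. They obtain differentials without knowing the answer in advance. Norms supply periodicity classes and predict differentials, a vanishing theorem forces further differentials, and restriction to a subgroup shows that a differential is non-trivial. We study the class $v_k^{i_k}$, which has to be a permanent cycle.

At heights $p-1$ and $2$ we use equivariant methods, with the group $C_p$. This use of $C_p$ goes back to Ravenel \cite{Rav78} and Nave \cite{Nav10}. To treat all heights at once, we restrict to the automorphism group of the additive formal group in place of a finite subgroup. The key input is B\"okstedt's theorem that $\THH_*(\F_p)$ is zero in odd degrees. The resulting obstruction is evaluated by the formula for the norm of a sum. It is expressed through a natural class $e$, which measures the failure of a mod $p$ comodule to lift modulo $p^2$ (Section~\ref{subsec:e}).

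\begin{thmx}[Theorem~\ref{thm:obstruction}]\label{thm:C}
Let $X$ be a spectrum such that $Y=BP_*X$ is annihilated by $p$ and is concentrated in degrees divisible by $2p-2$. Then
\[
\alpha_1\, e^{p-1}=0\quad\text{in}\quad \Ext^{2p-1,\,2p-2}_{BP_*BP/p}(Y,Y).
\]
\end{thmx}

Theorem~\ref{thm:C} is a comodule form of two classical facts about $S/p$: its identity map has order $4$ when $p=2$, and it has no $A_p$-structure. Related uses of these facts appear in Schwede's work on the $p$-order \cite{Sch13}. The comparison of Hochschild cohomology with topological Hochschild cohomology in the proof follows an idea of Dugger and Shipley \cite{DS07}. On Frobenius twists, $e$ is an analog of the first universal class of Friedlander and Suslin \cite{FS97}.

We do not determine which sequences of exponents occur. The bound of Theorem~\ref{thm:A} is attained for $k=1$, but for $k=2$ it gives $8$, while the minimal exponent in \cite{BHHM08} is $32$. Two questions remain.

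\begin{quest}
Is $i_k$ always divisible by $2^{k+1}$ when $p=2$, and by $p^{\lfloor k/(p-1)\rfloor}$ when $p$ is odd?
\end{quest}

\begin{quest}
For a fixed prime, is there an infinite sequence of generalized Moore spectra with $i_k\leq C^k$ for some constant $C$ and all $k\geq 1$?
\end{quest}

\subsection{Summary of the contents}
Section~\ref{sec:prelim} fixes notation, recalls the algebraic restrictions on the exponents, and gives a formula for $e$. Section~\ref{sec:norm} contains the equivariant differentials that start the induction. In Section~\ref{sec:obstruction} we prove Theorem~\ref{thm:C} and apply it to runs of equal exponents. Sections~\ref{sec:two} and~\ref{sec:odd} show that the obstruction is non-zero, at the prime $2$ and at odd primes respectively. Appendix~\ref{sec:app} contains the cohomology computations needed at odd primes.

\section{Preliminaries}\label{sec:prelim}

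All spectra are $p$-local, and $\Z$ stands for $\Z_{(p)}$. We write $(A,\Gamma)=(BP_*,BP_*BP)$, with the Hazewinkel generators and $v_0=p$, and we put $(\bar A,\bar\Gamma)=(A/p,\Gamma/p)$. We use right comodules, so the coaction on $A$ is $\eta_R$. Shifts of internal degree are usually omitted. The formulas for $\eta_R$ and for the coproduct $\Delta$ that we use are in \cite[\S4.3]{Rav86}.

\subsection{Generalized Moore spectra}
We use the same definition as \cite{CH25}. The spectrum $S/(p^{i_0},\dots,v_n^{i_n})$ \emph{exists} if there are spectra $M_0=S,M_1,\dots,M_{n+1}$ such that $M_{k+1}$ is the cofiber of a self map $f_k$ of $M_k$ that induces multiplication by $v_k^{i_k}$ on $BP_*M_k$. Here all $i_k\geq 1$. Then
\[
BP_*M_k=A/J_k,\qquad J_k=(p^{i_0},\dots,v_{k-1}^{i_{k-1}}),
\]
and $v_k^{i_k}$ is primitive in $A/J_k$. We fix such a sequence from now on. The next lemma is well known.

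\begin{lem}\label{lem:alg}
Let $1\leq k<n$.
\begin{enumerate}
\item We have $i_k\leq p^{\nu_p(i_{k+1})}$. In particular, $\nu_p(i_k)\leq\nu_p(i_{k+1})$.
\item If $i_0\geq 2$, then $p\mid i_1$ and $i_k\leq p^{\nu_p(i_{k+1})-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $i=i_{k+1}$ and $\nu=\nu_p(i)$. We have
\begin{equation}\label{eq:etaR}
\eta_R(v_{k+1})\equiv v_{k+1}+y \mod (p,v_1,\dots,v_{k-1}),\qquad y=v_kt_1^{p^k}-v_k^pt_1 .
\end{equation}
Modulo $p$, the lowest power of $v_k$ in $(v_{k+1}+y)^i-v_{k+1}^i$ is $v_k^{p^\nu}$. This expression vanishes modulo $v_k^{i_k}$, which proves (1).

Let $i_0\geq 2$. From $\eta_R(v_1)=v_1+pt_1$ we get $p\mid i_1$, so $p\mid i$ by (1). Hence $\eta_R(v_{k+1}^i)\equiv(v_{k+1}+y)^i$ modulo $(p^2,v_1,\dots,v_{k-1})$. The least $l>0$ with $\binom{i}{l}\not\equiv0 \bmod p^2$ is $p^{\nu-1}$, and (2) follows in the same way.
\end{proof}

\subsection{Restriction to the additive formal group}
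Let $I=(v_1,v_2,\dots)\subset\bar A$, and let
\[
P=\bar\Gamma/I\bar\Gamma=\F_p[t_1,t_2,\dots].
\]
This Hopf algebra represents the strict automorphisms of the additive formal group. A $\bar\Gamma$-comodule annihilated by $I$ is the same as a $P$-comodule. Derived restriction
\[
\Psi=\F_p\otimes^{L}_{\bar A}(-)
\]
is a symmetric monoidal functor from the derived category of $\bar\Gamma$-comodules to that of $P$-comodules. For a $P$-comodule $N$ we have
\begin{equation}\label{eq:adj}
\Ext_{\bar\Gamma}(Y,N)=\Ext_P(\Psi Y,N).
\end{equation}
The \emph{weight} is the internal degree divided by $2p-2$. We write $C(P;Z)$ for the cobar complex, $H^*(P;Z)$ for its cohomology, and indicate weights by subscripts. Let $h_s=[t_1^{p^s}]\in H^1(P)_{p^s}$. The class $\alpha_1=[t_1]$ restricts to $h_0$.

\subsection{The class $e$}\label{subsec:e}
For every $\bar\Gamma$-comodule $Y$ there is a natural triangle
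\begin{equation}\label{eq:triangle}
\Sigma Y\longrightarrow \F_p\otimes^L_{\Z}Y\longrightarrow Y\xrightarrow{\ e\ }\Sigma^2Y
\end{equation}
in the derived category of $\bar\Gamma$-comodules. The class $e$ can be computed from any lift of the coaction.

\begin{lem}\label{lem:cocycle}
Let $\tilde Y$ be an $A$-module with $\tilde Y/p=Y$, and let $\tilde\psi\colon\tilde Y\to\tilde Y\otimes\Gamma$ be an $A$-linear lift of the coaction $\psi$. Put $Y'=p\tilde Y/p^2\tilde Y$, and let $\mu\colon Y\to Y'$ be multiplication by $p$. Then $\mu\circ e$ is represented, up to sign, by the cobar cocycle
\[
(\tilde\psi\otimes1-1\otimes\Delta)\tilde\psi\colon\ Y\longrightarrow Y'\otimes\bar\Gamma\otimes\bar\Gamma .
\]
\end{lem}

\begin{proof}
We may assume that $p^2\tilde Y=0$. For a $\bar\Gamma$-comodule $Z$, the triangle \eqref{eq:triangle} gives an exact sequence
\[
0\to\Ext^1_{\bar\Gamma}(Y,Z)\to\Ext^1_\Gamma(Y,Z)\to\Hom_{\bar\Gamma}(Y,Z)\xrightarrow{e^*}\Ext^2_{\bar\Gamma}(Y,Z).
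\]
The middle map sends an extension to the map induced by multiplication by $p$ on it. Pull back the extension of comodules $0\to Y'\otimes\Gamma\to\tilde Y\otimes\Gamma\to Y\otimes\Gamma\to0$ along $\psi$. On the result, multiplication by $p$ induces $\psi\mu$. Its pushout along $Y'\otimes\Gamma\to Y''=(Y'\otimes\Gamma)/\psi(Y')$ is therefore an extension of $\bar\Gamma$-comodules. A comparison of the exact sequences for $Y'$, $Y'\otimes\Gamma$ and $Y''$ shows that the boundary of this extension in $\Ext^2_{\bar\Gamma}(Y,Y')$ is $\pm\mu\circ e$. The pushout is split as an $A$-module by $\tilde\psi$, and computing the boundary with this splitting gives the stated cocycle.
\end{proof}

\begin{example}\label{ex:norm}
The norm of a sum is the sum of the norms plus a transfer. For a trivial $C_p$-action this reads $(x+x')^p=x^p+x'^p+p\,T(x,x')$. If the coaction of $Y$ contains the entry $t_1^{p^s}$ with $s\geq 1$, then Lemma~\ref{lem:cocycle} returns the transfer term
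\[
b_{s-1}=\tfrac1p\big(\Delta t_1^{p^s}-t_1^{p^s}\otimes1-1\otimes t_1^{p^s}\big)\equiv T\big(t_1^{p^{s-1}}\otimes1,\ 1\otimes t_1^{p^{s-1}}\big)\mod p .
\]
This class has weight $p^s$. At the prime $2$ it equals $h_{s-1}^2$.
\end{example}

\section{Differentials from equivariant methods}\label{sec:norm}

For a representation $V$, we write $a_V$ and $u_V$ for its Euler class and its orientation class, as in \cite[\S2.1]{DKLLW}. Every class in the Hurewicz image of $M_k$ is a permanent cycle in the homotopy fixed point spectral sequences below. This applies to all powers of $v_k^{i_k}$.

\begin{prop}\label{prop:base}
If $n\geq p-1$, then $p\mid i_{p-1}$. If moreover $p=2$, then $4\mid i_1$.
\end{prop}

\begin{proof}
Let $\E$ be the Morava $E$-theory of height $p-1$ of the Honda formal group, with a unit $u\in\pi_2\E$ and maximal ideal $\mathfrak m$. Let $C_p=\langle\gamma\rangle$ be a subgroup of the stabilizer group, and let $\rho$ be its real regular representation. The central subgroup $\F_p^\times$ forces $d_r=0$ for $r<2p-1$ in the $C_p$-homotopy fixed point spectral sequences of $\E$ and $\E\wedge M_{p-1}$.

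The norm $N_e^{C_p}(u)\in\pi_{2\rho}^{C_p}\E$ is an invertible permanent cycle, and
\[
D=\prod_{g\in C_p}g_*u=N_e^{C_p}(u)\,u_{2\rho}.
\]
The class $u_{2\rho}$ comes from the sphere, where its first differential is $\alpha_1P^1$ (at the prime $2$, $\eta\,Sq^2$). Let $c$ generate $H^2(C_p;\Z)$. The Wu formula gives $P^1u_{2\rho}=\pm\sum_{l=0}^{p-1}(lc)^{p-1}u_{2\rho}=\pm c^{p-1}u_{2\rho}$. So, up to a unit,
\begin{equation}\label{eq:HM}
d_{2p-1}(D)=\alpha_1c^{p-1}D .
\end{equation}
This is the differential of Hopkins and Miller; see \cite[\S2]{Nav10}. The group $C_p$ acts trivially on $\E_*/\mathfrak m$. The element $t_1(\gamma)$ is a unit, because $\gamma-1$ has valuation $1/(p-1)$. Hence the target of \eqref{eq:HM} is non-zero in $H^*(C_p;\E_*/\mathfrak m)$.

Suppose that the proposition fails. If $p$ is odd, then $i_0=\dots=i_{p-2}=1$ by Lemma~\ref{lem:alg}. So for every $p$, the ring $\E_0M_{p-1}$ is a quotient of the Witt vectors. Some iterate of $f_{p-1}$ induces $v_{p-1}^{ps}$ with $p\nmid s$. In $\E_*M_{p-1}$ this class is $D^{s(p^{p-1}-1)}$ times a unit of the Witt vectors. By \eqref{eq:HM} it supports a non-zero differential, which is a contradiction.
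\end{proof}

\begin{prop}\label{prop:44}
At the prime $2$, the spectrum $S/(2,v_1^4,v_2^4)$ does not exist.
\end{prop}

\begin{proof}
Let $M_2$ be any form of $S/(2,v_1^4)$. The $RO(C_2)$-graded homotopy fixed point spectral sequence of $BP_{\mathbb R}\langle2\rangle\wedge M_2$ has
\[
E_2=\F_2[\bar v_1,\bar v_2,u_\sigma^{\pm1},a_\sigma]/(\bar v_1^4),\qquad v_l=\bar v_lu_\sigma^{2^l-1}.
\]
It is a module over the spectral sequence of $BP_{\mathbb R}$. There the $\bar v_l$ and $a_\sigma$ are permanent cycles, and $d_3(u_\sigma^2)=\bar v_1a_\sigma^3$ and $d_7(u_\sigma^4)=\bar v_2a_\sigma^7$ \cite{HK01}. Therefore
\[
d_7(v_2^4)=d_7(\bar v_2^4u_\sigma^{12})=\bar v_2^5u_\sigma^8a_\sigma^7 .
\]
It remains to check that this target is non-zero on the $E_7$-page. For degree reasons, the only possible source of a $d_3$-differential is $\bar v_1^2\bar v_2^4u_\sigma^{10}a_\sigma^4$, and it hits $\bar v_1^3\bar v_2^4u_\sigma^8a_\sigma^7$ instead. The only possible source of a $d_5$-differential is
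\[
\bar v_1\bar v_2^4u_\sigma^{11}a_\sigma^2=v_1\cdot\bar v_2^4u_\sigma^{10}a_\sigma^2 .
\]
The class $v_1$ is a permanent cycle, since it comes from $\pi_2(S/2)$. So this source supports a $d_3$-differential with the non-zero target $\bar v_1^2\bar v_2^4u_\sigma^9a_\sigma^5$. Thus $v_2^4$ is not a permanent cycle.
\end{proof}

\section{An obstruction to realizing torsion comodules}\label{sec:obstruction}

\subsection{Hochschild cohomology of $\F_p$}
Let $Z$ be an $\F_p$-bimodule over $\Z$. We write $\HH^s(Z)$ and $\THH^s(Z)$ for $\pi_{-s}$ of the spectrum of bimodule maps $\F_p\to Z$, formed over $\Z$ and over the sphere respectively. We need three facts.

\begin{enumerate}
\item[(a)] We have $\HH^*(\F_p)=\F_p[e]$, where $e$ is the class that defines \eqref{eq:triangle}. For $\bar\Gamma$-comodules $Y$ and $Y'$, we have $\HH^*(\RHom_\Gamma(Y,Y'))=\Ext^*_{\bar\Gamma}(Y,Y')$.
\item[(b)] The group $\THH^s(\F_p)$ is zero for odd $s$. This is dual to B\"okstedt's theorem \cite{Bok85}.
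\item[(c)] If $\pi_lZ=0$ for $l>0$, then $\HH^s(Z)\to\THH^s(Z)$ is bijective for $s\leq2p-2$ and injective for $s=2p-1$.
\end{enumerate}
To see (c), put $\Lambda=\F_p\otimes^L_\Z\F_p$. The fiber of $\F_p\wedge\F_p\to\Lambda$ has homotopy in degrees $\geq2p-2$. So the fiber of $\Lambda\wedge_{\F_p\wedge\F_p}\F_p\to\F_p$ has homotopy in degrees $\geq2p-1$, and we map it into $Z$.

Let $\Der$ denote homotopy classes of derivations of associative ring spectra. The relative associative cotangent complex of $\Z\to\F_p$ is the fiber of $\Lambda\to\F_p$, which is $\Sigma\F_p$. This gives an exact sequence, natural in $Z$,
\begin{equation}\label{eq:der}
\Der(\F_p,\Sigma Z)\longrightarrow\Der(\Z,\Sigma Z)\xrightarrow{\ \partial\ }\THH^1(Z).
\end{equation}
Let $\kappa\in\Der(\Z,\Sigma^{2p-2}\F_p)$ classify the square-zero extension $\tau_{\leq2p-3}S\to\Z$. It is non-zero, because the first $k$-invariant of the sphere is non-zero.

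\begin{lem}\label{lem:kappa}
The class $\partial\kappa\in\THH^{2p-2}(\F_p)$ is a non-zero multiple of $e^{p-1}$.
\end{lem}

\begin{proof}
The group $\Der(\F_p,\Sigma^{2p-2}\F_p)=\THH^{2p-1}(\F_p)$ vanishes by (b). This forces $\partial\kappa\neq0$. By (a) and (c), the group $\THH^{2p-2}(\F_p)$ is spanned by $e^{p-1}$.
\end{proof}

\subsection{The obstruction}

\begin{thm}\label{thm:obstruction}
Let $X$ be a spectrum such that $Y=BP_*X$ is annihilated by $p$ and is concentrated in degrees divisible by $2p-2$. Then $\alpha_1e^{p-1}=0$ in $\Ext_{\bar\Gamma}^{2p-1,2p-2}(Y,Y)$.
\end{thm}

\begin{proof}
We use $BP$-based synthetic spectra \cite[\S4]{Pst23}. They form a stable symmetric monoidal $\infty$-category with a compatible $t$-structure, whose heart is the category of $\Gamma$-comodules. The unit $\one$ has truncations $\tau_{\leq l}\one=C\tau^{l+1}$, with layers $\Sigma^{0,-l}C\tau$. Let $\nu X$ be the synthetic analog of $X$, and put
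\[
G_X(B)=\operatorname{map}(\nu X,B\otimes\nu X).
\]
This is an exact and lax monoidal functor from synthetic spectra to spectra, and there is a monoidal transformation $G_S\to G_X$. By the identification of $C\tau$-modules with complexes of comodules,
\[
\pi_{l-s}\,G_X(\Sigma^{0,-l}C\tau)=\Ext^{s,l}_\Gamma(Y,Y).
\]
These groups vanish for $0<l<2p-2$. Hence
\[
R:=G_X(\tau_{\leq2p-3}\one)\simeq G_X(C\tau)=\RHom_\Gamma(Y,Y).
\]

The map $\tau_{\leq2p-2}\one\to\tau_{\leq2p-3}\one$ is a square-zero extension \cite[Corollary~7.4.1.28]{HA}. Applying $G_X$, we get a derivation $\delta\in\Der(R,\Sigma F)$, where $F=G_X(\Sigma^{0,-(2p-2)}C\tau)$. Note that $\Sigma^{-(2p-2)}F$ has no homotopy in positive degrees.

For $X=S$, the only non-zero group $\Ext_\Gamma^{s,2p-2}(A,A)$ is the one generated by the class that detects $\alpha_1$. So in this case $R=\Z$, the ideal is $F_0=\Sigma^{2p-3}\Z/p$, and the extension is $\tau_{\leq2p-3}S\to\Z$. By naturality, for general $X$ the restriction of $\delta$ to $\Z$ is the image of $\kappa$ under $F_0\to F$.

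The ring $R$ has no homotopy in positive degrees, and $p=0$ in $\pi_0R$. So there is a map of $\Z$-algebras $\F_p\to R$, and $\delta|_\Z$ extends to $\F_p$. By \eqref{eq:der},
\begin{equation}\label{eq:zero}
\partial(\delta|_\Z)=0\quad\text{in }\THH^1(F).
\end{equation}

We now compute this class in a second way. The ideal $\Sigma^{0,-(2p-2)}C\tau$ is a module over the commutative algebra $C\tau$. Therefore $F_0\to F$ extends to a map of $\F_p$-bimodules over $\Z$,
\[
F_1:=F_0\otimes^L_\Z\F_p=\Sigma^{2p-3}\F_p\oplus\Sigma^{2p-2}\F_p\longrightarrow F .
\]
Its restriction to the first summand is multiplication by $\alpha_1$. We have
\[
\THH^1(F_1)=\THH^{2p-2}(\F_p)\oplus\THH^{2p-1}(\F_p),
\]
and the second group is zero. The composite $F_0\to F_1\to\Sigma^{2p-3}\F_p$ is an equivalence. So Lemma~\ref{lem:kappa} shows that $\partial(\delta|_\Z)$ is a non-zero multiple of the image of
\[
\alpha_1e^{p-1}\in\Ext^{2p-1,2p-2}_{\bar\Gamma}(Y,Y)=\HH^1(F).
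\]
The map $\HH^1(F)\to\THH^1(F)$ is injective, by (c) applied to $\Sigma^{-(2p-2)}F$. The theorem follows from \eqref{eq:zero}.
\end{proof}

\subsection{Runs of equal exponents}\label{subsec:runs}
Suppose that
\begin{equation}\label{eq:run}
i_k=i_{k+1}=\dots=i_m=q,\qquad\text{where } k\geq1,\quad m=k+p-1\leq n .
\end{equation}
By Lemma~\ref{lem:alg}, we have $i_0=1$, the number $q=p^r$ is a power of $p$, and $i_l\leq q$ for $l<k$. Put
\[
j=k+r,\qquad L=J_{m+1}/J_k,\qquad N=L/IL .
\]
The $P$-comodule $N$ has the basis $y_a=v_{k+a}^q$ for $0\leq a<p$.

\begin{cor}\label{cor:run}
For every map of $\bar\Gamma$-comodules $V\to L$, the composite of $\alpha_1e^{p-1}\colon V\to\Sigma^{2p-1}V$ with $V\to L\to N$ is zero in $\Ext^{2p-1}_{\bar\Gamma}(V,N)$.
\end{cor}

\begin{proof}
The comodule $L$ is the $BP$-homology of the fiber of $M_k\to M_{m+1}$. It satisfies the hypotheses of Theorem~\ref{thm:obstruction}, and the class $\alpha_1e^{p-1}$ is natural.
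\end{proof}

In the next two sections we find comodules $V$ for which this composite is non-zero.

\section{The prime $2$}\label{sec:two}

At the prime $2$, the ring $H^*(P)$ is the cohomology of the Steenrod algebra, with its internal degree as the weight. We use two of Adams's results \cite{Ada60}; see also \cite[\S3.4]{Rav86}. The group $H^2(P)$ is spanned by the products $h_sh_{s'}$, and $h_0h_s^2\neq0$ for $s\geq3$.

\begin{prop}\label{prop:two}
If $p=2$, then $i_k\neq i_{k+1}$ for $1\leq k<n$.
\end{prop}

\begin{proof}
Otherwise we are in the situation \eqref{eq:run}. Proposition~\ref{prop:base} and Lemma~\ref{lem:alg} give $r\geq2$, and Proposition~\ref{prop:44} excludes $(k,r)=(1,2)$. So $j\geq4$. Raising \eqref{eq:etaR} to the power $q$, we get
\[
\eta_R(v_{k+1}^q)\equiv v_{k+1}^q+v_k^q\,t_1^{2^j}+v_k^{2q}\,t_1^{q}\mod J_k .
\]

Suppose first that $k\geq2$. Let $V$ be the free $\bar A$-module on $y_0,y_1,z$, with $y_0$ and $z$ primitive and
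\[
\psi(y_1)=y_1\otimes1+y_0\otimes t_1^{2^j}+z\otimes t_1^q .
\]
This is a comodule. It maps to $L$ by $y_a\mapsto v_{k+a}^q$ and $z\mapsto v_k^{2q}$, and $z$ goes to zero in $N$. If $k=1$, we let $V$ be free on $y_0,y_1$, with
\[
\psi(y_1)=y_1\otimes1+y_0\otimes(t_1^{2^j}+v_1^qt_1^q).
\]
This is a comodule because $v_1$ is invariant modulo $2$, and it maps to $L$ in the same way.

In both cases \eqref{eq:adj} gives $\Ext_{\bar\Gamma}(V,N)=H^*(P;\Hom(V/IV,N))$. We compute $e$ by Lemma~\ref{lem:cocycle}, lifting the coaction by the same formulas. When $k=1$, the term $v_1^qt_1^q$ contributes a cochain in the ideal $(2,v_1)$, because $q\geq2$. By Example~\ref{ex:norm}, the class of Corollary~\ref{cor:run} is therefore the image of $h_0h_{j-1}^2\neq0$ under the inclusion of the subcomodule
\[
\F_2\{y_1\mapsto y_0\}\subset\Hom(V/IV,N).
\]

The kernel of this map on $H^3$ is a quotient of $H^2$ of the cokernel. Filter the cokernel by weight. In the relevant internal degree, the graded pieces contribute the groups $H^2(P)_w$ with
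\[
w<0,\qquad w=1,\qquad\text{or (if $k\geq 2$)}\quad w=1+2^j-2^r .
\]
The last number has $k+1\geq3$ non-zero binary digits. None of these weights is a sum of two powers of $2$, so all these groups vanish. Hence the class is non-zero, which contradicts Corollary~\ref{cor:run}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The exponents increase strictly by Lemma~\ref{lem:alg} and Proposition~\ref{prop:two}, and $4\mid i_1$ by Proposition~\ref{prop:base}. Suppose that $i_k\geq2^{k+1}$. Then $2^{k+1}\mid i_{k+1}$ by Lemma~\ref{lem:alg}. Since $i_{k+1}>i_k$, we get $i_{k+1}\geq2^{k+2}$. Finally, $\nu_2(i_1\cdots i_n)\geq2+2+3+\dots+n=\frac{n(n+1)}2+1$.
\end{proof}

\section{Odd primes}\label{sec:odd}

In this section $p$ is odd, and we assume \eqref{eq:run} with $k\geq7p$. Proposition~\ref{prop:base} and Lemma~\ref{lem:alg} give $q\geq p$. We derive a contradiction.

\subsection{A cover of $L$}
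Consider the upper triangular matrices, with indices $0\leq b\leq a<p$,
\[
T_{b,a}=t_{a-b}^{p^b},\qquad \Phi_{b,a}=v_{k+a-b}^{p^b}.
\]
A superscript $(s)$ denotes the entrywise $p^s$-th power. Let $\mathfrak a_s=(v_1^{p^s},\dots,v_{p-1}^{p^s})\subset\bar A$, which is an invariant ideal. We have $\Delta T\equiv T\otimes T$ modulo $\mathfrak a_0$. So there is a comodule $W^{(s)}$, free over $\bar A/\mathfrak a_s$ on $x_0,\dots,x_{p-1}$, with
\[
\psi(x_a)=\sum_b x_b\otimes T^{(s)}_{b,a}.
\]

Recall the formula $\sum^Ft_l\,\eta_R(v_{l'})^{p^l}=\sum^Fv_l\,t_{l'}^{p^l}$ in $\bar\Gamma$. Modulo $(v_1,\dots,v_{k-1})$, the formal sums agree with ordinary sums in degrees below $|v_{2k}|$. Since $m<2k$, this gives
\begin{equation}\label{eq:matrix}
T\cdot\eta_R(\Phi)\equiv\Phi\cdot T^{(k)}\mod(v_1,\dots,v_{k-1}).
\end{equation}
Let
\[
L'=(v_1^q,\dots,v_m^q)/(v_1^q,\dots,v_{k-1}^q),
\]
a quotient of invariant ideals of $\bar A$. It maps onto $L$, and $L'/IL'=N$. The $q$-th power of \eqref{eq:matrix} says that $x_b^*\otimes x_a\mapsto\Phi^{(r)}_{b,a}$ is a map of comodules
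\begin{equation}\label{eq:cover}
(W^{(r)})^\vee\otimes_{\bar A}W^{(j)}\longrightarrow L' .
\end{equation}
Here the dual is taken over $\bar A/\mathfrak a_r$.

The row $b=0$ of $\Phi^{(r)}$ consists of the generators $y_a$, and the other rows lie in $I^qL'$. The relations among the $y_a$ in $L'$ have coefficients in $I^q$. So, putting $N_l=W^{(j)}/I^l$ for $1\leq l\leq q$, we have
\[
L'/I^qL'\cong N_q,\qquad N=N_1 .
\]

\begin{lem}\label{lem:class}
There is a class $\epsilon\in H^2(P;\End N)_0$ with the following properties.
\begin{enumerate}
\item For $V=L'$, the class of Corollary~\ref{cor:run} corresponds under \eqref{eq:adj} to the pullback of $\pm h_0\epsilon^{p-1}$ along $\Psi L'\to N$.
\item The class $\epsilon^{p-1}$ is the image of $\pm b_{j-1}b_j\cdots b_{j+p-3}$ under the inclusion $\F_p\{y_{p-1}\mapsto y_0\}\subset\End N$.
\end{enumerate}
\end{lem}

\begin{proof}
For $2\leq l\leq q$, lift $N_l$ to a free module over $A/(p,v_1,v_2,\dots)^l$, and lift the coaction by the matrix $T^{(j)}$. In Lemma~\ref{lem:cocycle} we then have $Y'=N_{l-1}$. So the composite $N_l\xrightarrow{e}\Sigma^2N_l\to\Sigma^2N_{l-1}$ is represented, up to sign, by the matrix of cochains
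\[
\tfrac1p\big(\Delta T^{(j)}-T^{(j)}\otimes T^{(j)}\big).
\]
Let $\epsilon$ be its reduction modulo $I$. Since $q\geq p$, we can compose $p-1$ of these maps, starting from $N_q$. The map $L'\to N$ factors through $N_q$, so (1) follows from the naturality of $e$.

The matrix $\epsilon$ is strictly upper triangular. By Example~\ref{ex:norm}, its entries next to the diagonal are $b_{j-1},\dots,b_{j+p-3}$. This proves (2).
\end{proof}

The projection $\Psi L'\to N$ need not split. The next lemma provides a substitute for a splitting, in which the extra factor has small weights.

Let $U=\Psi\big((W^{(r)})^\vee\big)$, and let $\pi\colon U\to H_0U\to\F_p$ be evaluation on the primitive $x_0$. We give $x_0^*$ weight $0$. By the Koszul resolution, the homology of $U$ is finite and lies in homological degrees $\geq0$. Its weights are of the form
\[
-q\,\frac{p^b-1}{p-1}+q\sum_{l\in K}\frac{p^l-1}{p-1},\qquad 0\leq b<p,\quad K\subset\{1,\dots,p-1\}.
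\]
They are multiples of $q$, of absolute value less than $qp^{p-1}$.

\begin{lem}\label{lem:section}
The map $\pi\otimes1\colon U\otimes N\to N$ factors through $\Psi L'\to N$.
\end{lem}

\begin{proof}
For $r\leq s\leq j$, put $Z_s=\Psi(W^{(j)}/\mathfrak a_s)$. We have $H_0Z_s=N$, and the homology of $Z_s$ lies in degrees $0,\dots,p-1$. Comparing Koszul resolutions, we see that $Z_{s+1}\to Z_s$ is zero on homology in positive degrees.

A composite of $p-1$ maps that vanish on homology, between complexes whose homology lies in degrees $1,\dots,p-1$, is null. Since $r+p-1\leq j$, it follows that $\tau_{\geq1}Z_{r+p-1}\to\tau_{\geq1}Z_r$ is null. So $Z_{r+p-1}\to Z_r$ factors through a map $N\to Z_r$, which is the identity on $H_0$. With \eqref{eq:cover} we obtain
\[
U\otimes N\longrightarrow U\otimes Z_r=\Psi\big((W^{(r)})^\vee\otimes^L_{\bar A}W^{(j)}/\mathfrak a_r\big)\longrightarrow\Psi L'\longrightarrow N .
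\]
A map from a connective complex to a comodule is determined by its effect on $H_0$. There the composite is $\pi\otimes1$.
\end{proof}

\subsection{Non-triviality of the obstruction}

\begin{prop}\label{prop:odd}
If $p$ is odd, then \eqref{eq:run} cannot hold with $k\geq7p$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:run} and Lemmas~\ref{lem:class} and~\ref{lem:section}, the cup product
\begin{equation}\label{eq:cup}
(h_0\pi)\cup\epsilon^{p-1}\in H^{2p-1}(P;U^\vee\otimes\End N)_1
\end{equation}
is zero. We show that both factors are non-zero, and then that the cup product is injective in this degree.

The cofiber of $\pi^\vee\colon\F_p\to U^\vee$ has cohomology in degrees $\geq0$ and in weights divisible by $p$. So $H^0(P;-)$ of this cofiber vanishes in weight $1$. Hence $h_0\pi\neq0$.

Filter the cokernel of $\F_p\{y_{p-1}\mapsto y_0\}\subset\End N$ by weight. The graded pieces contribute groups $H^{2p-3}(P)_w$, where either $w\leq0$ or $w$ is a sum of at most $p-2$ consecutive powers of $p$. These groups vanish by Lemma~\ref{lem:interval}(1). So Lemmas~\ref{lem:class}(2) and~\ref{lem:interval}(2) give $\epsilon^{p-1}\neq0$.

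Finally, consider the cup product of cochains
\[
C(P;U^\vee)_1\otimes C(P;\End N)_0\longrightarrow C(P;U^\vee\otimes\End N)_1 .
\]
Filter $U^\vee$ and $\End N$ by one-dimensional pieces. Then the cone of this map is built from the cones of the maps
\[
C(P)_{w'}\otimes C(P)_{w''}\longrightarrow C(P)_{w'+w''},
\]
shifted into equal or higher cohomological degrees. Here $w'\equiv1\bmod p$, $|w'|<p^{r+p}$, and $p^j\mid w''$. Since $j\geq(r+p)+6p$, Lemma~\ref{lem:separate} shows that all these cones are acyclic in degrees $\leq2p-2$. So the cup product is injective on $H^{2p-1}$. By the K\"unneth theorem the class \eqref{eq:cup} is non-zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The first statement is Proposition~\ref{prop:odd}. Let $7p\leq k\leq n-p$, and suppose that $\nu_p(i_k)=\nu_p(i_{k+p})=r$. By Lemma~\ref{lem:alg}, the exponents $i_k,\dots,i_{k+p-1}$ are divisible by $p^r$ and at most $p^r$. So they are all equal, which is impossible. Hence $\nu_p(i_{k+p})>\nu_p(i_k)$.

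Proposition~\ref{prop:base} and Lemma~\ref{lem:alg} give $\nu_p(i_{7p})\geq1$ whenever $n\geq 7p$. The bound follows for $k\geq7p$, and it is vacuous for $k<7p$.
\end{proof}

\subsection{Summary of the obstructions}
The table lists the cases that we excluded and the classes that exclude them.

\begin{center}
\begin{tabular}{llll}
\toprule
Prime & Excluded case & Obstruction & Proof\\
\midrule
odd & $p\nmid i_{p-1}$ & $\alpha_1c^{p-1}$ & Proposition~\ref{prop:base}\\
$2$ & $4\nmid i_1$ & $\alpha_1c$ & Proposition~\ref{prop:base}\\
$2$ & $i_1=i_2=4$ & $\bar v_2a_\sigma^7$ & Proposition~\ref{prop:44}\\
$2$ & $i_k=i_{k+1}$, other cases & $h_0h_{j-1}^2$ & Proposition~\ref{prop:two}\\
odd & $i_k=\dots=i_{k+p-1}$, $k\geq7p$ & $h_0b_{j-1}\cdots b_{j+p-3}$ & Proposition~\ref{prop:odd}\\
\bottomrule
\end{tabular}
\end{center}

\appendix

\section{Cohomology of $P$}\label{sec:app}

Let $p$ be odd. We use the May spectral sequence in the form given in \cite[\S3.2]{Rav86}, and we index its generators by intervals of integers:
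\[
E_1=\Lambda\big(h_{[x,y)}:0\leq x<y\big)\otimes\F_p\big[b_{[x,y)}:1\leq x<y\big]\Longrightarrow H^*(P).
\]
In the usual notation, $h_{[x,y)}=h_{y-x,x}$ and $b_{[x,y)}=b_{y-x,x-1}$. These generators have degrees $1$ and $2$, and both have weight $p^x+\dots+p^{y-1}$. With a suitable choice of signs,
\[
d_1h_{[x,y)}=\sum_{x<z<y}h_{[x,z)}h_{[z,y)},\qquad d_1b_{[x,y)}=0 .
\]
The generators $h_{[x,x+1)}=h_x$ and $b_{[x,x+1)}=b_{x-1}$ are permanent cycles.

For a monomial, let $n_x$ be the number of its factors whose interval contains $x$. The weight of the monomial is $\sum n_xp^x$, and its degree is at least $\max n_x$.

\begin{lem}\label{lem:interval}
Let $w=p^c+p^{c+1}+\dots+p^{c+l-1}$ with $c,l\geq1$.
\begin{enumerate}
\item If $l\leq p-2$, then $H^{2p-3}(P)_w=0$.
\item If $l=p-1$, then $b_{c-1}b_c\cdots b_{c+p-3}\neq0$ in $H^{2p-2}(P)_w$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a monomial of weight $w$ and degree at most $2p-3$. We claim that no carry occurs in the sum $\sum n_xp^x$. Suppose otherwise. Every carry is at most $1$. Let $s$ be the least position with $n_s\geq p$, and let $s'\geq s$ be least such that there is no carry out of position $s'+1$.

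The digits of $w$ are $0$ or $1$. So $n_{s'+1}=0$, and the digit at $s'+1$ is $1$. Also $n_{s'}\geq p-1$, so at least $p-1$ factors have $s'$ as their largest element. The non-zero digits of $w$ are consecutive, so the digit at $s-1$ is at most the digit at $s$. Hence $n_s-n_{s-1}\geq p$, and at least $p$ factors have $s$ as their least element.

A factor counted in both groups has the interval $[s,s'+1)$. All such factors, with at most one exception, have degree $2$. The degree of the monomial is therefore at least $p+(p-1)-1=2p-2$. This contradiction proves the claim.

Thus the intervals of the monomial partition $[c,c+l)$, and its degree is at most $2l$. This proves (1). If $l=p-1$ and the degree is $2p-3$, then all the intervals have length $1$, so the monomial is a permanent cycle. Hence no differential hits the product in (2).
\end{proof}

Let $\mathcal C$ be a summand of the complex $(\Lambda(h_{[x,y)}),d_1)$ on which all the numbers $n_x$ are fixed. Call $z\geq 1$ \emph{good} if $n_{z-1}=n_z\not\equiv0\bmod p$. The proof of the next lemma is a local version of Kostant's Laplacian argument in Lie algebra cohomology.

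\begin{lem}\label{lem:good}
If there are more than $d$ good integers, then $H^d(\mathcal C)=0$.
\end{lem}

\begin{proof}
Let $z$ be good. In every monomial of $\mathcal C$, the number of factors $h_{[x,z)}$ equals the number of factors $h_{[z,y)}$. Call it the number of \emph{cuts} at $z$. Write $d_1=d_z+d'$, where $d_z$ splits an interval at $z$ and $d'$ splits it elsewhere.

On monomials with exactly one cut at $z$, define
\[
\sigma(h_{[x,z)}h_{[z,y)}\,\omega)=h_{[x,y)}\,\omega .
\]
Then $\sigma d'=-d'\sigma$. On monomials with no cut at $z$ we have $\sigma d_z=n_z$.

Let $\zeta=\zeta_0+\zeta_1+\cdots$ be a cocycle, sorted by the number of cuts at $z$. Then $d_z\zeta_0+d'\zeta_1=0$, so $n_z\zeta_0=d'\sigma\zeta_1$. Hence every monomial of $\zeta-n_z^{-1}d_1\sigma\zeta_1$ has a cut at $z$. This modification preserves the property that every monomial has a cut at some other given integer.

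So $\zeta$ is cohomologous to a cocycle all of whose monomials have cuts at all good integers. Such a monomial has degree greater than $d$.
\end{proof}

\begin{lem}\label{lem:separate}
Let $w'\equiv1\bmod p$ with $|w'|<p^a$, and let $p^c\mid w''$ with $c\geq a+6p$. Then the cone of the product
\[
C(P)_{w'}\otimes C(P)_{w''}\longrightarrow C(P)_{w'+w''}
\]
is acyclic in degrees $\leq2p-2$.
\end{lem}

\begin{proof}
Call a monomial \emph{split} if $n_x=0$ for some $x$ with $a<x<c$. The split monomials span a summand of $(E_1,d_1)$, and so do the others. Let $w_0$ be either $w'$ or $0$. We first show that in weight $w_0+w''$ and degree $\leq2p-2$, the non-split summand has no $d_1$-cohomology.

Consider any monomial of this weight and of degree at most $2p-2$. For $a<x\leq c$, the number
\[
\kappa_x=p^{-x}\Big(\sum_{y<x}n_yp^y-w_0\Big)
\]
is an integer. It lies in $\{0,1,2\}$, because $n_y\leq2p-2$ and $|w_0|<p^{x-1}$. For $a<x<c$ we have
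\begin{equation}\label{eq:carry}
n_x=p\kappa_{x+1}-\kappa_x .
\end{equation}

Suppose that the monomial is not split. Its intervals have at most $4p-4$ endpoints. So at least $2p-1$ integers $z$ with $a+2\leq z<c$ are not endpoints. For such a $z$ we have $n_{z-1}=n_z>0$. By \eqref{eq:carry}, this gives $\kappa_{z-1}=\kappa_z$ and $n_z\in\{p-1,2p-2\}$.

Let $u$ be the number of $b$-factors whose interval contains $z$. The degree is at least $n_z+u$. We claim that $p\nmid n_z-u$. If $n_z-u=p$, then the degree is at least $3p-4>2p-2$. If $n_z=u$, then the monomial is a product of $p-1$ generators $b_{[x,y)}$, all containing $z$. The valuation of its weight then lies strictly between $0$ and $c$, which is not true of $w_0+w''$. This proves the claim.

So the exterior part of the monomial has at least $2p-1$ good integers. The differential $d_1$ preserves the polynomial part of a monomial and the numbers $n_x$ of its exterior part. Lemma~\ref{lem:good} now shows that the non-split summand is acyclic in degrees $\leq2p-2$.

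Next suppose that the monomial is split, with $n_x=0$. By \eqref{eq:carry} we have $\kappa_x=0$. So the factors below $x$ have total weight $w_0$, and those above $x$ have total weight $w''$. In particular, split monomials of weight $w''$ only involve integers greater than $a$, while monomials of weight $w'$ only involve integers less than $a$.

It follows that multiplication identifies $(E_1)_{w'}\otimes(E_1)_{w''}^{\mathrm{split}}$ with a summand of $(E_1)_{w'+w''}$, in total degrees $\leq2p-1$. In degrees $\leq2p-2$ this is the whole split summand. Since $w'\neq0$, the first factor lies in positive degrees, so only degrees $\leq 2p-2$ of the second factor occur. Therefore the product
\[
(E_2)_{w'}\otimes(E_2)_{w''}\longrightarrow(E_2)_{w'+w''}
\]
is bijective in degrees $\leq2p-2$ and injective in degree $2p-1$. The product of cochains preserves the May filtration, and each weight is finite-dimensional. The lemma follows from the spectral sequence of the filtered cone.
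\end{proof}

\end{document}
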